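\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\W{\mathcal W}
\def\H{\mathsf H}
\def\gtop{g_{\rm top}}
\def\ghr{g_{\rm hr}}

\begin{document}

\title[Triple cup products and the homotopy ribbon genus]
{Triple cup products, signature defects\\ and the homotopy ribbon genus of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homotopy ribbon genus of a knot can exceed its topological
four--genus by an arbitrarily large amount. Hence the higher genus form of the
topological slice--ribbon conjecture is false.
\end{abstract}

\maketitle

\section{Introduction}

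Fox asked whether every slice knot is ribbon \cite{Fox}. If a knot $K\subset S^3$
bounds a ribbon surface $F\subset B^4$, then the inclusion of exteriors induces an epimorphism
$$\pi_1(X_K)\longrightarrow \pi_1(X_F).$$
Casson and Gordon singled out this property for disks \cite{CG2}. It makes sense
for any locally flat surface, and a surface which has it is called \emph{homotopy ribbon}.
Let $\gtop(K)$ be the least genus of a connected oriented locally flat surface in $B^4$
bounded by $K$, and let $\ghr(K)$ be the least genus of a homotopy ribbon one.

The topological slice--ribbon conjecture states that $\gtop(K)=0$ implies $\ghr(K)=0$
(compare \cite[Problem 4.22]{Kirby}). In arbitrary genus, the problem is whether
the inequality $\gtop\leq \ghr$ is always an equality. It is the topological counterpart
of the question whether the smooth four--genus equals the ribbon genus.
Surfaces which are not homotopy ribbon are easy to obtain, by connected sum with a knotted sphere.
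To our knowledge, however, no knot was known for which such surfaces achieve a smaller genus.\\

\emph{Our purpose is to show that the two genera differ.}

\begin{theorem}
\label{th:genus}
For any integer $n\geq 1$, there is a knot $K\subset S^3$ such that
$$\ghr(K)\geq \gtop(K)+n.$$
\end{theorem}

The lower bound needs only a homological hypothesis. Set $\Lambda=\Z[t^{\pm1}]$ and let $M_K$ be
the result of $0$--surgery on $K$. By a \emph{ribbon filling} of $K$, we mean a compact connected
oriented topological $4$--manifold $W$ with boundary $M_K$, such that
$H_1(M_K;\Z)\to H_1(W;\Z)$ is bijective and $H_1(M_K;\Lambda)\to H_1(W;\Lambda)$ is surjective.

\begin{theorem}
\label{th:filling}
For any integer $n\geq 1$, there are a knot $K\subset S^3$ and an integer $g$
with the following properties.
\begin{itemize}
\item[\rm(a)] The knot $K$ bounds a locally flat surface of genus $g$ in $B^4$.
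\item[\rm(b)] Any ribbon filling $W$ of $K$ satisfies $b_2(W)\geq 2g+2n$.
\end{itemize}
\end{theorem}

\noindent
Our surfaces are produced by Freedman's embedding theorem, and their genus is positive.
So we settle neither the case of disks nor the smooth problem.\\

The starting point is Massuyeau's classification of closed $3$--manifolds up to $Y_2$--equivalence
\cite{Mas}. He marks the manifolds by an identification of their homology, and uses that triple cup
products with cyclic coefficients can be varied while homology and linking pairing stay fixed.
The reason is that surgery along a $Y$--graph adds a $3$--torus to the fundamental class, and this torus
contributes a determinant \cite[Lemma 3.2]{Mas}. (He traces that formula back to Turaev.)
We apply the same principle with twisted coefficients. Our knots are marked by an epimorphism
onto a solvable group $\Gamma_0$, their triple cup products modulo $47$ are prescribed by means
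of $3$--tori, and their twisted Betti numbers are adjusted afterwards.

The closest earlier work is that of Park and Powell \cite{PP}. They obstruct homotopy ribbon disks
by the image of $[M_K]$ in the third homology of a metabelian group, an invariant which goes back to
Cochran \cite[Section 10]{Co}, and they point out that it might fail to vanish on a slice knot.
We show that an obstruction of this kind does fail for general surfaces in positive genus.
For this, we embed $\Gamma_0$ into a larger solvable group $\Gamma$ in which the class of $M_K$ dies,
and we realize $\Gamma$ as the group of a surface. The key feature of $\Gamma$ is a Jordan block
in its Alexander module, which prevents one of the three factors of a cup product from extending.

The other tools have a long history. The use of Casson--Gordon signatures \cite{CG1} to control
which characters extend over the exterior of a surface is due to Gilmer \cite{Gi}.
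The construction of a topological $4$--manifold by cancelling hyperbolic planes from a stable model
is in the spirit of Hambleton and Kreck \cite{HK}. Freedman's theory has been used to build surfaces
with group $\Z$ by Feller and Lewark \cite{FL} and by Conway, Piccirillo and Powell \cite{CPP},
and disks with group $\Z[1/2]\rtimes\Z$ by Friedl and Teichner \cite{FrT}.
Those surfaces are all homotopy ribbon.\\

Section \ref{sec:review} collects what we need from $4$--dimensional surgery.
Section \ref{sec:invariants} describes how three invariants of $M_K$ are constrained by a ribbon filling.
In Section \ref{sec:construction}, we define the groups $\Gamma_0\subset\Gamma$ and
construct a surface with group $\Gamma$. The two theorems are deduced in Section \ref{sec:proofs}.
The purely algebraic statements are gathered in an appendix.\\

All manifolds are compact and oriented, and $4$--manifolds are topological and connected.
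Homology has integer coefficients unless others are indicated, and $\chi$ denotes the Euler characteristic.

\section{Review of surgery on four--manifolds}
\label{sec:review}

\subsection{Cancellation of hyperbolic planes}

Let $W$ be a $4$--manifold with fundamental group $\pi$. The left $\Z[\pi]$--module $\pi_2(W)$
carries a Hermitian intersection form $\lambda$, with
$\lambda(xv,x'v')=x\lambda(v,v')\overline{x'}$. For $x\in \Z[\pi]$, we set
$$\H(x)=\begin{pmatrix}0&x\\ \overline{x}&0\end{pmatrix}.$$

\begin{theorem}[Freedman; see \cite{FQ,FT,PRT}]
\label{th:Freedman}
Assume that $\pi$ is solvable and has no element of order $2$. If $2r$ elements of $\pi_2(W)$
have Gram matrix $\H(1)^{\oplus r}$, then $W$ is homeomorphic to $W'\,\sharp\, r(S^2\times S^2)$
for some $4$--manifold $W'$.
\end{theorem}

\noindent
This is the sphere embedding theorem. Indeed, solvable groups are good, and here a class $v$ with $\lambda(v,v)=0$
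is represented by a framed immersed sphere with zero self-intersection number.
Note that $W'$ has the same boundary and fundamental group as $W$, and that $\chi(W')=\chi(W)-2r$.

\begin{lemma}
\label{lem:bordism}
Let $\pi$ be a finitely presented group with $H_1(\pi)=\Z$ and $H_2(\pi)=0$. Let $K$ be a knot
of Arf invariant zero, and let $\kappa:\pi_1(M_K)\to\pi$ induce an isomorphism on $H_1$ and satisfy
$\kappa_*[M_K]=0\in H_3(\pi)$. Then $M_K$ bounds a $4$--manifold $W$ with $\pi_1(W)=\pi$,
the inclusion inducing $\kappa$, such that $\chi(W)=2r$ and the Gram matrix of some $2r$ elements of
$\pi_2(W)$ has augmentation $\H(1)^{\oplus r}$.
\end{lemma}

\begin{proof}
We have $H_2(\pi;\Z/2)=0$. By the Atiyah--Hirzebruch spectral sequence, the kernel of
$\Omega_3^{\rm spin}(\pi)\to H_3(\pi)$ has order at most $2$. Since $\Z$ is a retract of $\pi$, this kernel
maps isomorphically to $\Omega_3^{\rm spin}(\Z)=\Z/2$, where the class of $M_K$ is the Arf invariant.
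So $M_K$ bounds a spin $4$--manifold $W$ over $\pi$, and surgeries in the interior give $\pi_1(W)=\pi$.

As $H_1(M_K)\to H_1(W)$ is bijective, duality shows that $H_3(W)=0$, that $H_2(W)$ is free of rank $\chi(W)$
and that the intersection form is unimodular. This form is even. After connected sums with copies of the
$\pm E_8$--manifold it has signature zero, so it is hyperbolic. Finally, $\pi_2(W)\to H_2(W)$ is
surjective because $H_2(\pi)=0$.
\end{proof}

\subsection{Exteriors of surfaces}

Let $\Sigma_g$ be the connected surface of genus $g$ with one boundary component. For a knot $K$, we set
$$M_{K,g}=X_K\cup(\Sigma_g\times S^1),$$
where $\partial\Sigma_g$ is glued to the longitude and $S^1$ to the meridian. Thus $M_{K,0}=M_K$.

\begin{lemma}
\label{lem:exterior}
Assume that $M_{K,g}=\partial W$, that $\chi(W)=2g$ and that the meridian normally generates $\pi_1(W)$.
Then $K$ bounds a locally flat surface of genus $g$ in $B^4$.
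\end{lemma}

\begin{proof}
The manifold $W\cup(\Sigma_g\times D^2)$ has boundary $S^3$, in which $\partial\Sigma_g\times 0$ is $K$.
It is simply connected and has Euler characteristic $1$. So it is contractible,
hence homeomorphic to $B^4$ \cite{FQ}.
\end{proof}

Let $\partial W=M_{K,g}$ and $\partial W'=M_{K',g'}$. We glue $W$ to $W'$ along solid tori
$D^2\times S^1$, where $D^2$ is a disk in the interior of $\Sigma_g$ and of $\Sigma_{g'}$.
The result $W\natural W'$ has boundary $M_{K\sharp K',g+g'}$ and Euler characteristic $\chi(W)+\chi(W')$.
If $\pi_1(W')=\Z$ is generated by the meridian, then $\pi_1(W\natural W')=\pi_1(W)$.
The spheres of $W'$ are orthogonal to those of $W$, and they keep their intersection numbers,
with $t$ read as the meridian.

\begin{lemma}
\label{lem:block}
Let $m\in\Lambda$ satisfy $m(1)=1$. There are a knot $T_m$, whose Alexander module is presented by $\H(m)$,
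and a $4$--manifold $W_m$ with boundary $M_{T_m,1}$, such that $\pi_1(W_m)=\Z$ is generated by the meridian,
$\chi(W_m)=2$, and $\pi_2(W_m)$ is free with form $\H((t-1)m)$.
\end{lemma}

\begin{proof}
We use Levine's realization technique \cite{Le}. Let $L$ be a $0$--framed Hopf link in a ball disjoint
from an unknot $U$. Create two cancelling clasps between the components of $L$, and drag the finger which forms
one of them $j$ times around $U$. This is an isotopy of $L$ in $S^3$. It adds $\pm(t^j-1)$ to the equivariant
linking number of the components in $S^3\setminus U$, and it preserves their self-linking numbers.
So we can give $L$ the equivariant linking matrix $\H(m)$.

Surgery on $L$ yields $S^3$ again, and turns $U$ into a knot $T_m$. By attaching $2$--handles to $S^1\times B^3$
along $L\subset M_U$, we get a manifold $W'$ with boundary $M_{T_m}$, group $\Z$ and form $\H(m)$.
In particular, $\H(m)$ presents the Alexander module of $T_m$.

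Let $W''$ be the exterior of the unknotted surface of genus one bounded by $U$. It has group $\Z$ and
form $\H(t-1)$; see for instance \cite{CP}. Since $m\equiv 1$ modulo $t-1$, elementary operations transform
${\rm diag}(m,t-1)$ into ${\rm diag}(1,(t-1)m)$. Hence $W'\natural W''$ has the form $\H(1)\oplus\H((t-1)m)$.
The splitting given by Theorem \ref{th:Freedman} realizes the prescribed hyperbolic plane \cite{PRT},
and $W_m$ is the complementary summand.
\end{proof}

Let $\eta=\eta_1\cup\dots\cup\eta_l$ be a trivial link in $S^3$, disjoint from $K$, whose components have
linking number zero with $K$. Let $J$ be another knot. We replace a neighborhood of each $\eta_j$ by a copy of
$X_J$, exchanging meridians and longitudes. The ambient manifold is still $S^3$, and $K$ becomes the
\emph{satellite} $K(\eta,J)$. Collapsing each $X_J$ onto a solid torus defines a degree one map
\begin{equation}
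\label{eq:collapse}
M_{K(\eta,J)}\longrightarrow M_K,
\end{equation}
which is a homology equivalence over $\Lambda$. The next lemma is a variant of a result
of Cochran, Friedl and Teichner for disks \cite{CFT}.

\begin{lemma}
\label{lem:satellite}
Let $W$ be as in Lemma \ref{lem:exterior}, with $\pi_1(W)$ solvable and without elements of order $2$.
If every $\eta_j$ is null-homotopic in $W$ and if $J$ has Arf invariant zero, then $\gtop(K(\eta,J))\leq g$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:bordism} to $J$ and $\pi=\Z$, and call the resulting manifold $W_J$. Say $\chi(W_J)=2r$.
For each $j$, glue a copy of $W_J$ to $W$, by identifying the surgery solid torus of $M_J$ with a neighborhood
of $\eta_j$. The new manifold has boundary $M_{K(\eta,J),g}$, group $\pi_1(W)$ and Euler characteristic $2g+2rl$.
The group of each copy of $W_J$ maps trivially to $\pi_1(W)$. So the spheres provided by Lemma \ref{lem:bordism}
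now have Gram matrix exactly $\H(1)^{\oplus rl}$. We conclude by Theorem \ref{th:Freedman} and Lemma \ref{lem:exterior}.
\end{proof}

\section{Some invariants and ribbon fillings}
\label{sec:invariants}

We fix the prime $p=47$ and the field $\F=\Z/p$. The element $2\in\F^\times$ has order $23$, since
$2^{23}-1=47\cdot178481$. For $i\in\Z/23$, let $\F(i)$ be the $\Lambda$--module $\F$ on which $t$ acts by $2^i$.
An eigenvector of $t$ with eigenvalue $2^i$ is said to have \emph{weight} $i$.

\subsection{Twisted Betti numbers and ribbon fillings}

For a knot $K$, we set
$$h_i(K)=\dim H_1(M_K;\F(i)).$$
Let $i\neq0$. Then $h_i(K)$ can be read from the Alexander module, and it is additive under connected sum.
The groups $H_0$ and $H_3$ vanish, so that $\dim H_2(M_K;\F(i))=h_i(K)$, and $h_{-i}(K)=h_i(K)$ by duality.

\begin{lemma}
\label{lem:Betti}
Let $W$ be a ribbon filling of $K$. For any $i$, the restriction $H^1(W;\F(i))\to H^1(M_K;\F(i))$ is injective and
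\begin{equation}
\label{eq:upper}
\dim H_2(W;\F(i))\leq b_2(W)+h_i(K).
\end{equation}
Moreover, for $i\neq0$, we have
\begin{equation}
\label{eq:lower}
\dim H^1(W;\F(i))+\dim H^1(W;\F(-i))\geq h_i(K)-b_2(W).
\end{equation}
\end{lemma}

\begin{proof}
The pair $(W,M_K)$ has no homology over $\Lambda$ in degrees $0$ and $1$. The same then holds for
its homology and cohomology with coefficients in $\Z$ or $\F(i)$. This gives the injectivity and,
by duality, the vanishing of $H_3(W)$ with these coefficients. Hence $\chi(W)=b_2(W)=\dim H_2(W;\F)$ and
$$\dim H_2(W;\F(i))=b_2(W)+\dim H_1(W;\F(i))\qquad(i\neq0),$$
which implies (\ref{eq:upper}). The exact sequence of the pair gives
$$h_i(K)\leq\dim H_2(W,M_K;\F(i))+\dim H_1(W;\F(i)).$$
The first term on the right equals $\dim H_2(W;\F(-i))$, and (\ref{eq:lower}) follows.
\end{proof}

\subsection{Triple cup products and ribbon fillings}

Let $\phi_j\in H^1(M_K;\F(i_j))$ for $j=1,2,3$, where $i_1+i_2+i_3=0$. Their \emph{triple cup product} is
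$$\langle\phi_1\cup\phi_2\cup\phi_3,[M_K]\rangle\in\F.$$
It vanishes if the three classes extend to a ribbon filling, because $[M_K]$ bounds there.
It is preserved by the map (\ref{eq:collapse}).

We shall compute such products as in \cite[Lemma 3.2]{Mas}. Three commuting elements $x_1,x_2,x_3$ of a group $\pi$
define a map from the $3$--torus, hence a class $[x_1,x_2,x_3]\in H_3(\pi)$. For homomorphisms
$\phi_j:\pi\to\F$, and with a suitable orientation of the torus, we have
\begin{equation}
\label{eq:det}
\langle\phi_1\cup\phi_2\cup\phi_3,[x_1,x_2,x_3]\rangle=\det\left(\phi_j(x_k)\right)_{j,k}.
\end{equation}

\subsection{Signature defects and ribbon fillings}

A homomorphism $\phi$ from $\pi_1(M_K)$ to a finite group $G$ has a signature defect $\rho(M_K,\phi)\in\Q$.
Whenever $\phi$ extends to a $4$--manifold $W$ with boundary $M_K$, it is given by
$$\rho(M_K,\phi)=\frac{{\rm sign}(\widetilde W)}{|G|}-{\rm sign}(W),$$
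where $\widetilde W$ is the associated $G$--cover. Assume that $\phi$ sends $e$ components of $\eta$ to elements
of order $p$, and the other ones to $1$. Denote its composition with (\ref{eq:collapse}) by $\phi$ too.
With a suitable sign convention for the Levine--Tristram signature $\sigma_J$, the satellite formula reads
\begin{equation}
\label{eq:rho}
\rho(M_{K(\eta,J)},\phi)=\rho(M_K,\phi)+\frac{e}{p}\sum_{\zeta^p=1}\sigma_J(\zeta).
\end{equation}
We refer to \cite{CHL,CO} for these facts. A cocycle representing $\phi\in H^1(M_K;\F(i))$ defines
a homomorphism to $G=\F(i)\rtimes\Z/23$, and we write $\rho(M_K,\phi)$ for its signature defect.

\begin{lemma}
\label{lem:rho}
If $\phi\in H^1(M_K;\F(i))$ extends to a ribbon filling $W$, then
$$|\rho(M_K,\phi)|\leq 2b_2(W)+\max_j h_j(K).$$
\end{lemma}

\begin{proof}
The manifold $\widetilde W$ is a $\Z/p$--cover of the $23$--fold cyclic cover $W_{23}$ of $W$.
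The module $\F[\Z/p]$ has a filtration with $p$ trivial quotients. Therefore
$$|{\rm sign}(\widetilde W)|\leq\dim H_2(\widetilde W;\F)\leq p\dim H_2(W_{23};\F)=p\sum_{j\in\Z/23}\dim H_2(W;\F(j)),$$
and we apply (\ref{eq:upper}).
\end{proof}

\begin{corollary}
\label{cor:forcing}
Fix $K$, $\eta$ and an integer $B$. Let $J$ be a connected sum of sufficiently many right-handed trefoils,
and let $W$ be a ribbon filling of $K(\eta,J)$ with $b_2(W)\leq B$. If the pull-back of
$\phi\in H^1(M_K;\F(i))$ by (\ref{eq:collapse}) extends to $W$, then $\phi$ vanishes on every $\eta_j$.
\end{corollary}

\begin{proof}
The numbers $h_j(K(\eta,J))$ do not depend on $J$, and there are finitely many pairs $(i,\phi)$.
By Lemma \ref{lem:rho}, the last term of (\ref{eq:rho}) is bounded independently of $J$.
The sum of signatures is a nonzero constant times the number of trefoils, so $e=0$ when this number is large.
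\end{proof}

\section{A surgery construction}
\label{sec:construction}

We now build a surface of some genus $g$, whose boundary has $h_i=2g+1$ for twelve values of $i$
and has three nonzero triple cup products.

\subsection{The groups $\Gamma_0$ and $\Gamma$}

Let $V$ be the $\F$--vector space with the following basis, on which $t$ acts diagonally:
$$
\begin{array}{c|cccccccc}
\hbox{vector}&a&b&c&b'&c'&u&v&w\\ \hline
\hbox{weight}&1&3&-4&4&-3&-11&7&-9
\end{array}
$$
These weights and their opposites form the set
$$\W=\{\pm1,\pm3,\pm4,\pm7,\pm9,\pm11\}\subset\Z/23.$$
Let $\nu:V\to V$ send $b$ to $b'$, $c$ to $c'$ and the other basis vectors to $0$.
Then $\nu^2=0$ and $t\nu t^{-1}=2\nu$. Let $\omega$ be the alternating form with
$\omega(b,c')=\omega(c,b')=1$, all other pairs of basis vectors being orthogonal.
It is preserved by $t$ and by $1+\nu$. We give $P=V\times\F$ the product
$$(x,z)(x',z')=\left(x+x',\,z+z'+\tfrac12\omega(x,x')\right).$$
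This is a finite group of exponent $p$ with $H_1(P)=V$. We write $x$ for $(x,0)$, and we let
isometries of $\omega$ act on $P$ through the first factor.

Let $D=\{y^d:d\in\Z[1/2]\}$ be a multiplicative copy of $\Z[1/2]$. We let $y^d$ act on $P$ by $1+d\nu$,
and we set $N=P\rtimes D$. The element $a$ is central in $N$, so $t$ extends to an automorphism of $N$ by
$$t\,y^d\,t^{-1}=a^d\,y^{2d}.$$
Our two groups are
$$\Gamma_0=P\rtimes\langle t\rangle\ \subset\ \Gamma=N\rtimes\langle t\rangle.$$
The quotient $\Gamma/P$ is the Baumslag--Solitar group $\langle t,y\mid tyt^{-1}=y^2\rangle$.
Hence $\Gamma$ is finitely presented, solvable and without elements of order $2$.
Since $t-1$ is invertible on $V$ and on $H_1(N)=V/\nu V\oplus D$, both $\Gamma_0$ and $\Gamma$ have
Abelianization $\langle t\rangle$. Being solvable, they are normally generated by $t$.

For a basis vector $x$ of weight $i$, the $x$--coordinate defines a cocycle on $\Gamma_0$ which vanishes at $t$.
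We denote it, and its class in $H^1(\Gamma_0;\F(i))$, by $x^*$. For $i\neq0$, the group $H^1(\Gamma_0;\F(i))$
consists of the $t$--equivariant maps $V\to\F(i)$. So it is spanned by $x^*$ if some basis vector $x$
has weight $i$, and it is zero otherwise. We consider three elements of $H^3(\Gamma_0;\F)$:
$$\theta_1=a^*\cup b^*\cup c^*,\qquad\theta_2=b'^*\cup u^*\cup v^*,\qquad\theta_3=c'^*\cup u^*\cup w^*.$$

The following properties are established in the Appendix (Lemmas \ref{lem:low} and \ref{lem:psi}).
\begin{itemize}
\item[(P1)] We have $H_2(\Gamma)=0$.
\item[(P2)] For $i\in\W$, we have $\dim H_1(\Gamma;\F(i))+\dim H_1(\Gamma;\F(-i))=1$.
\item[(P3)] For $i\in\W$, the map $H_2(\Gamma_0;\F(i))\to H_2(\Gamma;\F(i))$ is surjective.
\item[(P4)] Some $\psi\in H_3(\Gamma_0)$ maps to $0\in H_3(\Gamma)$ and satisfies
$\langle\theta_j,\psi\rangle\neq0$ for $j=1,2,3$.
\end{itemize}
We fix such a class $\psi$.

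\subsection{Realization of $\psi$ by a knot}

A \emph{marking} of a knot $K$ is an epimorphism $\kappa:\pi_1(M_K)\to\Gamma_0$ which sends a meridian to $t$.
The \emph{class} of the marked knot is $\kappa_*[M_K]\in H_3(\Gamma_0)$. For any knot $T$, we mark $K\sharp T$ by means
of the degree one map $M_{K\sharp T}\to M_K$ which collapses $X_T$. This does not change the class.

\begin{lemma}
\label{lem:knot}
There is a marked knot $K_0$ of class $\psi$ and of Arf invariant zero, such that
$H_2(M_{K_0};\F(i))\to H_2(\Gamma;\F(i))$ is surjective for every $i\in\W$.
\end{lemma}

\begin{proof}
We first find a closed connected $3$--manifold $M$ and an epimorphism $\kappa:\pi_1(M)\to\Gamma_0$, such that
$\kappa_*[M]=\psi$ and $\kappa$ is surjective on $H_2(-;\F(i))$ for all $i$.
The subgroup $\Gamma_1=P\times\langle t^{23}\rangle$ has index prime to $p$ in $\Gamma_0$,
so $H_2(\Gamma_1;\F)$ maps onto $H_2(\Gamma_0;\F(i))$. By universal coefficients, and because $P$ has exponent $p$,
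the group $H_2(\Gamma_1;\F)$ is generated by classes coming from closed surfaces and from the lens space $L(p,1)$.
We replace each surface by its product with $S^1$, and we take each of these $3$--manifolds with both orientations.
Let $M$ be their connected sum with a $3$--manifold representing $\psi$, and with enough copies of $S^1\times S^2$
to make $\kappa$ surjective.

Next, let $\mu\subset M$ be a framed knot with $\kappa(\mu)=t$. Let $R$ be the kernel of $\kappa$,
and let $R'$ be the kernel of the natural map
$$R\longrightarrow\bigoplus_{i\in\W}H_1(M;\F(i)).$$
It is normal in $\pi_1(M)$. Since $0\notin\W$, the operator $\mu-1$ is injective on the finite Abelian
group $R/R'$, hence bijective. As $t$ normally generates $\Gamma_0$, it follows that $\mu$ normally generates $\pi_1(M)/R'$.

Let $Y$ be the result of surgery on $\mu$, and let $K_0\subset Y$ be the dual knot.
Its meridian is a parallel of $\mu$. By the Lickorish--Wallace theorem, surgery on some framed link
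$L\subset Y\setminus K_0$ transforms $Y$ into $S^3$. Passing a component of $L$ through $K_0$ is an isotopy in $Y$,
and it multiplies the class of this component in $\pi_1(M)$ by any chosen conjugate of $\mu^{\pm1}$.
So we can assume that all components of $L$ belong to $R'$.

We now regard $K_0$ as a knot in $Y_L=S^3$. The manifold $M_L$ is a Dehn filling of its exterior.
The map $\kappa$ extends over the trace of the surgery on $L$. It induces an epimorphism
$\pi_1(M_L)\to\Gamma_0$ which sends $[M_L]$ to $\psi$. In particular $H_1(M_L)$ is infinite, so $M_L=M_{K_0}$.
For $i\in\W$, the components of $L$ vanish in $H_1(M;\F(-i))$, so they have zero intersection with $H_2(M;\F(i))$.
Hence $H_2(M\setminus L;\F(i))\to H_2(M;\F(i))$ is surjective. Together with (P3), this gives the required surjectivity.

If the Arf invariant of $K_0$ is nonzero, we add a trefoil summand.
The surjectivity persists, since a degree one map is onto in twisted homology.
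\end{proof}

\subsection{Realization of $\Gamma$ by a surface}

\begin{lemma}
\label{lem:main}
There are a marked knot $K_1$ of class $\psi$, an integer $g$ and a $4$--manifold $W$ with boundary $M_{K_1,g}$,
such that the following conditions hold.
\begin{itemize}
\item[\rm(a)] We have $\chi(W)=2g$ and $\pi_1(W)=\Gamma$, and the inclusion of $X_{K_1}$ induces the marking.
\item[\rm(b)] For any $i\in\W$, we have $h_i(K_1)=2g+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_0$ be given by Lemma \ref{lem:knot}, and write $M=M_{K_0}$ and $h_i=h_i(K_0)$. For $i\in\W$, one of the
weights $\pm i$ occurs in $V$. The marking being surjective, we get $h_i\geq1$.
By (P1) and (P4), Lemma \ref{lem:bordism} applies with $\pi=\Gamma$. It provides a manifold $W_0$ with $\chi(W_0)=2r$.

Let $i\in\W$. We compute the rank of the intersection pairing between $H_2(W_0;\F(i))$ and $H_2(W_0;\F(-i))$.
With coefficients in $\F(i)$, it is the rank of the last map in the exact sequence
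$$0\to H_3(W_0)\to H_3(W_0,M)\to H_2(M)\to H_2(W_0)\to H_2(W_0,M).$$
We have $\dim H_2(W_0)-\dim H_3(W_0)=2r+\dim H_1(\Gamma;\F(i))$, and duality gives
$\dim H_3(W_0,M)=\dim H_1(\Gamma;\F(-i))$. By (P2), the rank is therefore
\begin{equation}
\label{eq:rank}
2r+1-h_i.
\end{equation}
There is also an exact sequence
$$\F(i)\otimes_{\Z[\Gamma]}\pi_2(W_0)\longrightarrow H_2(W_0;\F(i))\longrightarrow H_2(\Gamma;\F(i))\longrightarrow0.$$
By Lemma \ref{lem:knot}, it shows that $H_2(W_0;\F(i))$ is spanned by spherical classes and by classes from $M$.
The latter lie in the radical of the pairing. So (\ref{eq:rank}) is also the rank of $\varepsilon_i\circ\lambda$
on $\pi_2(W_0)$, where $\varepsilon_i:\Z[\Gamma]\to\F$ sends $N$ to $1$ and $t$ to $2^i$.

We now raise all these ranks to $2r$. For each pair $\{i,-i\}\subset\W$, the Chinese remainder theorem
gives $m\in\Lambda$ such that
$$m(1)=1,\qquad\varepsilon_i(m)\neq0,\qquad\varepsilon_j(m)=0\ \hbox{ for all }j\in\W\setminus\{i\}.$$
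The forms $\H(m)$ and $\H((t-1)m)$ have rank $1$ under $\varepsilon_{\pm i}$, and they vanish under the other
$\varepsilon_j$, $j\in\W$. We add $h_i-1$ copies of the manifold $W_m$ of Lemma \ref{lem:block}, using the operation $\natural$.
Once this is done for all six pairs, $\varepsilon_i\circ\lambda$ has rank at least $2r$ for every $i\in\W$.

By Lemma \ref{lem:hermitian} from the Appendix, we obtain $2r$ spherical classes with Gram matrix exactly $\H(1)^{\oplus r}$
after adding finitely many further manifolds $W_m$, for which $\varepsilon_i(m)=0$ for all $i\in\W$.
Let $g$ be the total number of manifolds $W_m$ which have been added, and let $K_1$ be the connected sum of $K_0$ with
the corresponding knots $T_m$. We have built a manifold with boundary $M_{K_1,g}$, group $\Gamma$ and Euler
characteristic $2r+2g$. Theorem \ref{th:Freedman} removes $r$ copies of $S^2\times S^2$ from it, which proves (a).

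Finally, $h_i(T_m)$ is $2$ minus the rank of $\varepsilon_i(\H(m))$. For $i\in\W$, these ranks add up to $h_i-1$. Hence
$h_i(K_1)=h_i+2g-(h_i-1)=2g+1$.
\end{proof}

\section{Comparison of the two genera}
\label{sec:proofs}

\subsection{For ribbon fillings: proof of Theorem \ref{th:filling}}

Let $K_1$ and $g$ be given by Lemma \ref{lem:main}. The kernel of $\pi_1(X_{K_1})\to\Gamma_0$ is normally
generated by finitely many elements. We represent them by a link $\eta\subset X_{K_1}$, which we make trivial
in $S^3$ by crossing changes. Set $k=14n$. Let $K_2$ be the connected sum of $k$ copies of $K_1$,
and let $\widehat\eta$ be the union of the $k$ copies of $\eta$. Let $J$ be a connected sum of an even number of
right-handed trefoils, so large that Corollary \ref{cor:forcing} applies to $K_2$, $\widehat\eta$ and $B=2kg+2n$.
We claim that the knot
$$K=K_2(\widehat\eta,J)=\sharp^k\,K_1(\eta,J)$$
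and the integer $kg$ have the required properties.

By Lemma \ref{lem:satellite}, the knot $K_1(\eta,J)$ bounds a locally flat surface of genus $g$.
A boundary connected sum of $k$ such surfaces proves (a).

To prove (b), assume that $K$ has a ribbon filling $W$ with $b_2(W)=2kg+\delta$ and $\delta<2n$.
We identify the twisted cohomology of $M_K$ with that of $M_{K_2}$ by (\ref{eq:collapse}).
The manifold $M_{K_2}$ is the union of $k$ disjoint copies of $X_{K_1}$ and of the product of a planar surface
with a meridian. For $i\neq0$, this product is acyclic over $\F(i)$. Consequently,
$$H^1(M_K;\F(i))=H^1(X_{K_1},\partial X_{K_1};\F(i))^k=H^1(M_{K_1};\F(i))^k,$$
and classes in different summands have zero cup product.

By Lemma \ref{lem:Betti}, $H^1(W;\F(i))$ is a subspace of this space. By Corollary \ref{cor:forcing}, its elements
vanish on $\widehat\eta$, so that
$$H^1(W;\F(i))\subset H^1(\Gamma_0;\F(i))^k.$$
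Thus $H^1(W;\F(i))=0$ if $i\neq0$ is not a weight of $V$. If $i$ is the weight of the basis vector $x$,
we use $x^*$ to regard $H^1(W;\F(i))$ as a subspace $L_x\subset\F^k$. Let $d_x$ be its codimension.

For $i\in\W$, we have $h_i(K)-b_2(W)=k(2g+1)-2kg-\delta=k-\delta$. The only pairs of basis vectors with opposite
weights are $\{b,c'\}$ and $\{c,b'\}$. So (\ref{eq:lower}) gives
\begin{equation}
\label{eq:small}
d_a,\ d_u,\ d_v,\ d_w\leq\delta,\qquad d_b+d_{c'}\leq k+\delta,\qquad d_c+d_{b'}\leq k+\delta.
\end{equation}

The triple cup product of $\alpha\in L_a$, $\beta\in L_b$ and $\gamma\in L_c$ is
$\langle\theta_1,\psi\rangle\sum_{j=1}^k\alpha_j\beta_j\gamma_j$. It is zero since the three classes extend to $W$.
By (P4), the form $\sum_j\alpha_j\beta_j\gamma_j$ vanishes on $L_a\times L_b\times L_c$.
The same argument applies to $\theta_2$ and $\theta_3$. Lemma \ref{lem:diagonal} from the Appendix then yields
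\begin{equation}
\label{eq:large}
d_a+d_b+d_c\geq k,\qquad d_{b'}+d_u+d_v\geq k,\qquad d_{c'}+d_u+d_w\geq k.
\end{equation}
We add these three inequalities and use (\ref{eq:small}). This gives $3k\leq2k+7\delta$, that is $\delta\geq2n$,
a contradiction. \qed

\begin{remark}
For the exterior $W$ of Lemma \ref{lem:main}, the two sides of (\ref{eq:lower}) are both equal to $1$ when $i\in\W$.
In weight $1$, however, the class which accounts for this is dual to $y$, and it restricts to zero on the boundary.
A ribbon filling of the same size would have to use $a^*$ instead.
\end{remark}

\subsection{For surfaces in the ball: proof of Theorem \ref{th:genus}}

Let $K$ and $g$ be as in Theorem \ref{th:filling}, and let $F$ be a homotopy ribbon surface of genus $g'$ bounded by $K$.
It has a normal bundle \cite{FQ}. We have $H_1(X_F)=\Z$ and $\chi(X_F)=2g'$. We trivialize the normal bundle
so that the curves of $F$ are pushed off to null-homologous curves of $X_F$. Then $\partial X_F=M_{K,g'}$.

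Let $U$ be a handlebody with boundary $F\cup D^2$, and glue $U\times S^1$ to $X_F$ along $F\times S^1$.
The result $W$ has boundary $M_K$ and Euler characteristic $2g'$. Its group is a quotient of $\pi_1(X_F)$
by null-homologous elements. Hence $H_1(M_K)\to H_1(W)$ is bijective and $\pi_1(M_K)\to\pi_1(W)$ is surjective.
So $W$ is a ribbon filling with $b_2(W)=2g'$, and we conclude that $g'\geq g+n\geq\gtop(K)+n$. \qed

\section{Appendix}

We keep the notation of Section \ref{sec:construction}.

\subsection{Homology of the group $\Gamma$}

The group $D$ is locally cyclic. So, with coefficients in $\Z$ or $\F$, there are $t$--equivariant exact sequences
\begin{equation}
\label{eq:LHS}
0\longrightarrow H_q(P)_D\longrightarrow H_q(N)\longrightarrow H_1(D;H_{q-1}(P))\longrightarrow0.
\end{equation}
The action of $D$ on $P$ factors through a group of order $p$ generated by $y$. For any module $B$ over that
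group, we have
\begin{equation}
\label{eq:H1D}
H_1(D;B)=H_1(D;B^y)=D\otimes B^y.
\end{equation}
Indeed, this holds for each cyclic subgroup generated by $y^{1/2^j}$, and we pass to the limit.
Note that the factor $D$ raises weights by $1$. We shall also use Ganea's exact sequence
for the central extension $P$ of $V$:
\begin{equation}
\label{eq:Ganea}
V\longrightarrow H_2(P)\longrightarrow{\textstyle\bigwedge^2}V\stackrel{\omega}{\longrightarrow}\F.
\end{equation}

\begin{lemma}
\label{lem:low}
Properties {\rm (P1)}, {\rm (P2)} and {\rm (P3)} hold.
\end{lemma}

\begin{proof}
The space $V^y$ has the basis $a,b',c',u,v,w$. So the weights of $D\otimes V^y$ are
\begin{equation}
\label{eq:weights}
2,\quad5,\quad-2,\quad-10,\quad8,\quad-8,
\end{equation}
and none of them belongs to $\W\cup\{0\}$.

Since $t-1$ is invertible on $H_1(N)$, the Wang sequence identifies $H_2(\Gamma)$ with the coinvariants $H_2(N)_t$.
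By (\ref{eq:LHS}) and (\ref{eq:weights}), this is a quotient of the coinvariants of $H_2(P)$ under $t$ and $y$.
By (\ref{eq:Ganea}), and since $V_t=0$, these are the coinvariants of $\ker\omega\subset\bigwedge^2V$.
The part of weight $0$ of $\ker\omega$ is spanned by $b\wedge c'+b'\wedge c$. But $b\wedge c$ lies in $\ker\omega$, and
$$(y-1)(b\wedge c)=(b\wedge c'+b'\wedge c)+b'\wedge c',$$
where the last term has weight $1$. Hence the coinvariants vanish, which proves (P1).

The space $H_1(N;\F)$ has the basis $y,a,b,c,u,v,w$. In additive notation, we have
\begin{equation}
\label{eq:Jordan}
t\cdot y=2y+a,\qquad t\cdot a=2a.
\end{equation}
So $t$ has exactly one Jordan block for each of the weights $1,3,-4,-11,7,-9$, and no other block.
This list meets each pair $\{i,-i\}\subset\W$ once, which proves (P2).

Let $i\in\W$. The Wang sequence for $\Gamma$ reads
$$0\to\left(H_2(N;\F)\otimes\F(i)\right)_t\to H_2(\Gamma;\F(i))\to\left(H_1(N;\F)\otimes\F(i)\right)^t\to0.$$
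It receives a map from the same sequence for $P$ and $\Gamma_0$. This map is surjective on the left
by (\ref{eq:LHS}) and (\ref{eq:weights}). It is surjective on the right because, by (\ref{eq:Jordan}), every
eigenvector of $t$ in $H_1(N;\F)$ is a multiple of one of $a,b,c,u,v,w$. This proves (P3).
\end{proof}

\begin{lemma}
\label{lem:psi}
Property {\rm (P4)} holds.
\end{lemma}

\begin{proof}
Conjugation by $y$ acts trivially on $H_3(\Gamma)$. It sends $[b,u,v]$ to $[b,u,v]+[b',u,v]$,
and $[c,u,w]$ to $[c,u,w]+[c',u,w]$. So the elements
$$\psi_2=[b',u,v]\quad\hbox{and}\quad\psi_3=[c',u,w]$$
of $H_3(\Gamma_0)$ vanish in $H_3(\Gamma)$. By (\ref{eq:det}), $\langle\theta_j,\psi_l\rangle$ is $1$ for $j=l$
and $0$ otherwise. It is thus enough to find $\psi_1\in H_3(\Gamma_0)$ which vanishes in $H_3(\Gamma)$
and satisfies $\langle\theta_1,\psi_1\rangle\neq0$. We then add suitable multiples of $\psi_2$ and $\psi_3$ to it.

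Let $C$ be the centralizer of $P$ in $\Gamma$. It is a normal subgroup containing $s=t^{23}$, so it contains
$e=ysy^{-1}s^{-1}\in N$. The multiplication $P\times C\to\Gamma$ defines a bilinear product
$\times:H_2(P)\otimes H_1(C)\to H_3(\Gamma)$. Let $\beta\in H_2(P)$ be the class of the $2$--torus given by
the commuting elements $b$ and $c$. Conjugating by $y$, we get
\begin{equation}
\label{eq:conjugation}
\beta\times s=y\beta\times es=y\beta\times e+y\beta\times s\quad\in H_3(\Gamma).
\end{equation}

The term $y\beta\times e$ is the image of the class $[b+b',c+c',e]\in H_3(N)$. We claim that this class
comes from some $\xi\in H_3(P)$. The image of $e$ in $D$ is $y^{-q}$, where $q=2^{23}-1$ is divisible by $p$.
The map $H_1(\langle y^q\rangle;B)\to H_1(\langle y\rangle;B)=B^y$ is the norm.
So, by naturality of (\ref{eq:LHS}), the image of our class in $D\otimes H_2(P)^y$ is, up to sign,
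$$y\otimes(1+y+\dots+y^{q-1})\,y\beta.$$
We have $p\beta=0$, since $\beta$ comes from $H_2(\Z/p\times\Z/p)$. Modulo $p$, the polynomial
$1+y+\dots+y^{q-1}$ is divisible by $(y-1)^{p-1}$. Moreover $(y-1)^2$ kills $V$ and $(y-1)^3$ kills $\bigwedge^2V$,
so $(y-1)^5$ kills $H_2(P)$ by (\ref{eq:Ganea}). The image is therefore zero, and the claim follows.

We set $\psi_1=\xi+(y\beta-\beta)\times s$. This class is defined in $H_3(P\times\langle s\rangle)$, hence in
$H_3(\Gamma_0)$, and it vanishes in $H_3(\Gamma)$ by (\ref{eq:conjugation}). The restriction of $\theta_1$ to
$P\times\langle s\rangle$ is pulled back from $P$, so $\langle\theta_1,\psi_1\rangle=\langle\theta_1,\xi\rangle$.
The homomorphisms $a^*,b^*,c^*:P\to\F$ vanish on $\nu V$, so they extend to homomorphisms $N\to\F$ which are zero on $D$.
Computing in $N$ with (\ref{eq:det}), we obtain
$$\langle\theta_1,\xi\rangle=\langle a^*\cup b^*\cup c^*,[b+b',c+c',e]\rangle=a^*(e).$$
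By (\ref{eq:Jordan}), the class of $e$ in $H_1(N;\F)$ is $(1-t^{23})\cdot y=-23\cdot2^{22}\,a$. Hence $a^*(e)\neq0$.
\end{proof}

\subsection{Hermitian forms over $\Z[\Gamma]$}

Let $\varepsilon_0:\Z[\Gamma]\to\Z$ be the augmentation, with kernel $\mathfrak A$. Recall the maps
$\varepsilon_i:\Z[\Gamma]\to\F$ for $i\in\W$. We have $\varepsilon_i(\overline x)=\varepsilon_{-i}(x)$.
Let $\mathfrak J$ be the intersection of the kernels of the $\varepsilon_i$, $i\in\W\cup\{0\}$.

We choose $m_0\in\Lambda$ with $m_0(1)=1$, whose reduction modulo $p$ is a constant multiple of $\prod_{i\in\W}(t-2^i)$,
and we set $m_1=m_0+p(t-1)$. Since $t-1$ divides $m_0-1$, the ideal $(m_0,m_1)$ of $\Lambda$ contains $p$.
So it consists of all the polynomials killed by every $\varepsilon_i$, $i\in\W$, and it is stable under the involution.
Let $\mathfrak I\subset\mathfrak J$ be the two-sided ideal of $\Z[\Gamma]$ generated by $(t-1)m_0$ and $(t-1)m_1$.
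It is stable under the involution too.

\begin{lemma}
\label{lem:ideal}
We have $p\mathfrak A\subset\mathfrak I$, and some power of $\mathfrak J$ is contained in $\mathfrak I$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak I$ contains $p(t-1)$. Since $t$ normally generates $\Gamma$, the element $t-1$ generates $\mathfrak A$
as a two-sided ideal. This gives the first statement. It implies that $\mathfrak J/\mathfrak I$ embeds in
the quotient $A$ of $\F[\Gamma]$ by the two-sided ideal generated by $(t-1)m_0$.

In $A$, we have $t^{23}=1$. The quotient of $\Gamma$ by this relation is finite. Indeed, modulo the image of $P$,
it is $\Z/(2^{23}-1)\rtimes\Z/23$. So $A$ has finite dimension, and it is enough to show that $\mathfrak J$
annihilates every simple module $S$ over $A\otimes\overline\F$.

The normal $p$--subgroup $P$ acts trivially on $S$. The Abelian group $D$ has an eigenvector in $S$,
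with some character $\zeta$. If $\zeta\neq1$, then $\zeta^2\neq\zeta$, so the orbit of $\zeta$ under $t$ has $23$ elements.
Then all the $23$rd roots of unity are eigenvalues of $t$ on $S$. This is impossible, since $(t-1)m_0$ has only $13$ roots.
So $D$ fixes a nonzero vector and, $S$ being simple, $N$ acts trivially. Therefore $S$ is a line on which
$t$ acts by $2^i$ with $i\in\W\cup\{0\}$, and $\mathfrak JS=0$.
\end{proof}

\begin{lemma}
\label{lem:hermitian}
Let $\lambda$ be a Hermitian form on a left $\Z[\Gamma]$--module $\Pi$. Assume that the Gram matrix of some
$2r$ elements of $\Pi$ has augmentation $H=\H(1)^{\oplus r}$, and that $\varepsilon_i\circ\lambda$ has rank at least $2r$
for each $i\in\W$. Then the orthogonal sum of $\Pi$ with finitely many copies of
$\H((t-1)m_0)$ and $\H((t-1)m_1)$ contains $2r$ elements with Gram matrix $H$.
\end{lemma}

\begin{proof}
We write families of $2r$ elements as columns. By hypothesis, there are columns $\mathbf v_i$ such that
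$\varepsilon_i\lambda(\mathbf v_i,\mathbf v_{-i})=H$ for all $i\in\W\cup\{0\}$. (The conditions for $i$ and $-i$ are equivalent.)
By the Chinese remainder theorem, there are $f_i\in\Lambda$ such that $\varepsilon_j(f_i)$ is $1$ for $j=i$,
and $0$ for the other $j\in\W\cup\{0\}$. The column $\mathbf v=\sum_if_i\mathbf v_i$ has Gram matrix $H+E$,
where $E$ is Hermitian with entries in $\mathfrak J$.

Set $\ell=(p+1)/2$ and replace $\mathbf v$ by $(1-\ell EH)\mathbf v$. Since $H^2=1$, the Gram matrix becomes
$$(1-\ell EH)(H+E)(1-\ell HE)=H-pE+(\hbox{terms of degree at least $2$ in $E$}).$$
If $E$ has entries in $\mathfrak J^j+\mathfrak I$, the new error has entries in $\mathfrak J^{2j}+\mathfrak I$.
By Lemma \ref{lem:ideal}, after finitely many such steps, $E$ has entries in $\mathfrak I$.

We claim that $E=X+\overline X^{\,T}$ for some matrix $X$ with entries in $\mathfrak I$. Only a diagonal entry $x$ needs
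an argument. It satisfies $x=\overline x$ and $\varepsilon_0(x)=0$. As $\Gamma$ has no element of order $2$,
we can write $x=z+\overline z$ with $z\in\mathfrak A$. Then $x=x'+\overline{x'}$, where $x'=\ell x-pz$ belongs to $\mathfrak I$.

Each entry $X_{jk}$ is a finite sum of terms $x\,(t-1)m\,x'$, with $x,x'\in\Z[\Gamma]$ and $m\in\{m_0,m_1\}$.
For each term, we take a new copy of $\H((t-1)m)$, with basis $(\sigma,\tau)$. We subtract $x\sigma$ from the
$j$--th element of $\mathbf v$, and we add $\overline{x'}\tau$ to the $k$--th one.
Altogether, this subtracts $X+\overline X^{\,T}$ from the Gram matrix.
\end{proof}

\subsection{The diagonal trilinear form}

The last lemma and its proof are Tao's computation of the slice rank of a diagonal tensor \cite{Tao}.

\begin{lemma}
\label{lem:diagonal}
Let $L_1,L_2,L_3$ be subspaces of $\F^k$ of codimensions $d_1,d_2,d_3$. If the form $\sum_j\alpha_j\beta_j\gamma_j$
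vanishes on $L_1\times L_2\times L_3$, then $d_1+d_2+d_3\geq k$.
\end{lemma}

\begin{proof}
The space $L_1$ projects isomorphically onto some set of $k-d_1$ coordinates. So it contains a vector $\alpha$
with at least $k-d_1$ nonzero coordinates. The bilinear form $(\beta,\gamma)\mapsto\sum_j\alpha_j\beta_j\gamma_j$ then has
rank at least $k-d_1$. Since it vanishes on $L_2\times L_3$, its rank is at most $d_2+d_3$.
\end{proof}

\end{document}
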